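\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\avg}{\mathop{\mathbb{E}}}
\newcommand{\BD}{\operatorname{BD}}
\newcommand{\FC}{\operatorname{FC}}
\newcommand{\Cl}{\operatorname{Cl}}

\begin{document}
\title{Products of many infinite sets in sets of positive Banach density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable amenable groups $G$ in which every set of positive (left) Banach density contains a product $B_1B_2\cdots B_k$ of $k$ infinite sets. For each $k\geq 2$, they are exactly the infinite groups in which the elements with finitely many conjugates form a subgroup of finite index. This extends the higher order Erd\H{o}s sumset theorem from abelian groups to the largest possible class. The proof rests on a Fubini theorem for ergodic invariant means and uses no structure theory, not even the Kronecker factor.
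\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable amenable group. The \emph{Banach density} of $A\subseteq G$ is
\[
\BD(A):=\sup\Big\{\limsup_{n\to\infty}\frac{|A\cap F_n|}{|F_n|}\ :\ (F_n)\text{ a left F\o lner sequence for }G\Big\}.
\]
Erd\H{o}s conjectured that a set of natural numbers of positive density contains a sum $B+C$ of two infinite sets. Di Nasso, Goldbring, Jin, Leth, Lupini and Mahlburg \cite{DGJLLM} proved this for Banach density greater than $\frac12$. For an arbitrary infinite $G$ and $\BD(A)>\frac12$, they found injective sequences $(b_n)$ and $(c_n)$ with $c_n\in A$, with $b_ic_j\in A$ for $i\leq j$, and with $c_ib_j\in A$ for $i<j$. They obtained a full product set $BC\subseteq A$, with $C\subseteq A$, when the density is also witnessed by a two-sided F\o lner sequence.

Moreira, Richter and Robertson \cite{MRR} proved the conjecture, and found $BC\subseteq A$ whenever $A$ has positive density along a two-sided F\o lner sequence. See \cite{Host,KMRRshort} for shorter proofs of the conjecture, and \cite{MP} for a model-theoretic approach to infinite sumsets. Kra, Moreira, Richter and Robertson \cite{KMRR} found sums $B_1+\dots+B_k$ of any number of infinite sets in every set of natural numbers of positive Banach density, and strengthened this in \cite{KMRRfs}. The theorem of \cite{KMRR} was recently extended to all countably infinite abelian groups by Li and Su \cite{LS} and by Ackelsberg, Jamneshan and Shalom \cite{AJS}.

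Questions 5.19 and 5.20 of \cite{Problems} ask which amenable groups admit such a theorem for three factors, for two-sided and for one-sided F\o lner sequences respectively. We answer the one-sided question, for any number of factors. The \emph{FC-center} $\FC(G)$ is the normal subgroup of elements with finite conjugacy class, and $G$ is an \emph{FC-group} if $\FC(G)=G$.

\begin{thm}\label{main}
For a countably infinite amenable group $G$, the following are equivalent.
\begin{enumerate}
\item $\FC(G)$ has finite index in $G$.
\item For every $A\subseteq G$ with $\BD(A)>0$ and every $k\in\N$, there are infinite $B_1,\dots,B_k\subseteq G$ with $B_1B_2\cdots B_k\subseteq A$.
\item For every $A\subseteq G$ with $\BD(A)=1$, there are infinite $B,C\subseteq G$ with $BC\subseteq A$.
\end{enumerate}
In \textup{(2)} one may require that $B_1,\dots,B_{k-1}$ contain the identity, so that $B_k\subseteq A$.
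\end{thm}

The substance of the theorem is the implication (1)$\Rightarrow$(2) for $k\geq3$; for $k=2$ it follows from \cite{MRR} and Lemma \ref{fc} below. Condition (1) holds for many groups with no abelian subgroup of finite index, such as the restricted direct product of infinitely many copies of $S_3$ and the infinite extraspecial $p$-groups. More generally, it holds for every restricted direct product of finite groups and for every group with finite commutator subgroup.

The difficulty in building $B_1,\dots,B_k$ is that the factors of a product $b_1\cdots b_k$ may have been chosen in any of $k!$ orders. Each order corresponds to a different way of iterating an invariant mean, and iterated means do not commute in general. We show that they do commute on the functions that matter. Call an extreme point of the set of left invariant means \emph{ergodic}. For $S=\{i_1<\dots<i_r\}$, write $x_S:=x_{i_1}\cdots x_{i_r}$.

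\begin{thm}\label{fubini}
Let $m$ be an ergodic mean on a countable FC-group $G$. For each nonempty $S\subseteq\{1,\dots,k\}$, let $f_S$ be a bounded function on $G$. Then the iterated mean
\[
m_{x_{\sigma(1)}}\,m_{x_{\sigma(2)}}\cdots m_{x_{\sigma(k)}}\ \prod_{S}f_S(x_S)
\]
has the same value for all permutations $\sigma$ of $\{1,\dots,k\}$.
\end{thm}

Theorem \ref{fubini} takes the place of the symmetry of the Host--Kra cube measures \cite{HK}, which in \cite{KMRR} are conditioned on a prescribed vertex with the help of pronilfactors. The use of cubes to construct sumsets is due to \cite{KMRR}, and Li and Su \cite{LS} showed that for abelian groups the Kronecker factor suffices. Our argument uses only Hilbert space geometry and the method of Walsh's ergodic theorem \cite{Walsh}, so it also gives a short proof of the abelian case.

Section \ref{prelim} collects facts on means and proves two lemmas on commuting actions. Theorem \ref{fubini} is proved in Section \ref{secfubini}, and the implication (1)$\Rightarrow$(2) of Theorem \ref{main} in Section \ref{secfinite}. The implication (2)$\Rightarrow$(3) is trivial, and (3)$\Rightarrow$(1) is proved in Section \ref{secinfinite}. We do not settle the two-sided question, which is stated at the end of that section.

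All functions and Hilbert spaces are real. We write $e$ for the identity of $G$, $\Cl(t)$ for the conjugacy class of $t$, and $\avg_{g\in F}$ for the average over a finite set $F$.

\section{Preliminaries}\label{prelim}

\subsection{Means}

A \emph{mean} on a set $Y$ is a positive linear functional $\nu$ on $\ell^\infty(Y)$ with $\nu(1)=1$. We write $\nu_yf(y)$ for $\nu(f)$ and $\nu(X)$ for $\nu(1_X)$. Let $L^2(\nu)$ be the Hilbert space obtained from $\ell^\infty(Y)$ and the form $\langle f,f'\rangle=\nu(ff')$. Bounded functions act on $L^2(\nu)$ by multiplication, and $\nu$-preserving bijections of $Y$ act isometrically by composition.

If $\mu$ is a mean on $X$, then $(\mu\otimes\nu)(F):=\mu_x\nu_yF(x,y)$ defines a mean on $X\times Y$. In an iterated mean, the rightmost mean is applied first.

A bounded map $\xi$ from $X$ to a Hilbert space has a \emph{weak mean} $\bar\xi$, defined by $\langle\bar\xi,v\rangle=\mu_x\langle\xi(x),v\rangle$ for all $v$. If $\eta$ is a bounded map from $Y$ to the same space, then
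\begin{equation}\label{stable}
\mu_x\nu_y\langle\xi(x),\eta(y)\rangle=\langle\bar\xi,\bar\eta\rangle=\nu_y\mu_x\langle\xi(x),\eta(y)\rangle.
\end{equation}
We regard $L^2(\nu)$ as a closed subspace of $L^2(\mu\otimes\nu)$. The orthogonal projection of $F\in\ell^\infty(X\times Y)$ onto it is the weak mean of $x\mapsto F(x,\cdot)$.

\subsection{Amenable groups}

A sequence $(F_n)$ of nonempty finite subsets of $G$ is a \emph{left F\o lner sequence} if $|tF_n\triangle F_n|/|F_n|\to0$ for all $t\in G$. It is \emph{two-sided} if also $|F_nt\triangle F_n|/|F_n|\to0$ for all $t$. If $(F_n)$ is a left F\o lner sequence, so is $(F_ng_n)$ for any $g_n\in G$.

The limit of the averages over $F_n$ along a nonprincipal ultrafilter is a left invariant mean. Hence $\BD(A)>0$ implies $m(A)>0$ for some left invariant mean $m$. We use two standard facts. The first follows from the Krein--Milman theorem and the ergodicity of extreme invariant measures on $\beta G$.

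\begin{fact}\label{ergodic}
If some left invariant mean gives $A\subseteq G$ positive measure, then so does some ergodic mean. If $m$ is ergodic, then the only vectors of $L^2(m)$ fixed by all left translations are the constants.
\end{fact}

The second is the mean ergodic theorem. Both of its assertions are immediate for invariant vectors and for vectors $\pi(s)v-v$, and these span a dense subspace.

\begin{fact}\label{met}
Let $\pi$ be a homomorphism or an antihomomorphism from $G$ to the orthogonal group of a Hilbert space, and let $P$ be the projection onto the invariant vectors. Then $\avg_{t\in F_n}\pi(t)v\to Pv$ in norm for every two-sided F\o lner sequence $(F_n)$. Moreover, $m_t\langle u,\pi(t)v\rangle=\langle u,Pv\rangle$ for every two-sided invariant mean $m$.
\end{fact}

\subsection{FC-groups}

In an FC-group, a right translation is piecewise a left translation. This has the following consequences, of which the first two are classical (see \cite{Paterson}).

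\begin{lemma}\label{fc}
Let $G$ be a countable FC-group.
\begin{enumerate}
\item Every left F\o lner sequence is two-sided.
\item Every left invariant mean $m$ is right invariant.
\item If $m$ is such a mean and $\nu$ is a mean on a set $Y$, then the left and the right translations of the $G$-coordinate have the same invariant vectors in $L^2(m\otimes\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t\in G$. The sets $E_s:=\{g:\ gt=sg\}$, for $s\in\Cl(t)$, form a finite partition of $G$. For $X\subseteq G$, the set $Xt$ is the disjoint union of the sets $s(X\cap E_s)$. This gives (2). It also gives $|F_nt\setminus F_n|\leq\sum_s|sF_n\setminus F_n|$, which proves (1).

For (3), note that $F(gt,y)=\sum_s1_{E_s}(g)F(sg,y)$ for bounded $F$. This identity extends to $L^2(m\otimes\nu)$ by continuity, so left invariant vectors are right invariant. The converse is symmetric.
\end{proof}

\subsection{Two lemmas on commuting actions}

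In this subsection $G$ is any countable amenable group. When $l=0$, the first lemma is a case of \cite[Theorem 1.1]{ZK}. The proof follows Walsh's method \cite{Walsh}, in the form given to it by Austin \cite{Austin}.

\begin{lemma}\label{walsh}
Let $\nu$ be a mean on $Y$, and let $\tau_{-l},\dots,\tau_{-1},\tau_1,\dots,\tau_r$ be pairwise commuting $\nu$-preserving left actions of $G$ on $Y$. Put $T_0(g)=\mathrm{id}$ and, for $j>0$,
\[
T_j(g)=\tau_1(g)\cdots\tau_j(g),\qquad T_{-j}(g)=\tau_{-1}(g^{-1})\cdots\tau_{-j}(g^{-1}).
\]
Then for any $f_{-l},\dots,f_r\in\ell^\infty(Y)$, the averages
\[
\avg_{g\in F_n}\ \prod_{j=-l}^{r}f_j\circ T_j(g)
\]
converge in $L^2(\nu)$ along every two-sided F\o lner sequence $(F_n)$, and the limit does not depend on the sequence.
\end{lemma}

\begin{proof}
The last claim follows from convergence by interleaving two sequences. We prove convergence, for all $Y$ at once, by induction on $l+r$. The case $l+r=0$ is trivial. Replacing $F_n$ by $F_n^{-1}$ exchanges the roles of $l$ and $r$, so we may assume $r\geq1$. Put
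\[
\zeta(g):=\prod_{j<r}f_j\circ T_j(g),\qquad \Lambda_n\varphi:=\avg_{g\in F_n}\zeta(g)\cdot(\varphi\circ T_r(g)).
\]
The operators $\Lambda_n$ on $L^2(\nu)$ are uniformly bounded. Hence the vectors $\varphi$ for which $\Lambda_n\varphi$ converges form a closed subspace $V$. It suffices to show that $\Lambda_n\varphi\to0$ whenever $\varphi\perp V$, for then $V^\perp\subseteq V$ and so $V=L^2(\nu)$.

Suppose instead that $\varphi\perp V$ and $\lim_{\mathcal U}\|\Lambda_n\varphi\|>0$ for a nonprincipal ultrafilter $\mathcal U$ on $\N$. Take $\varphi'\in\ell^\infty(Y)$ so close to $\varphi$ that the uniformly bounded functions $\psi_n:=\Lambda_n\varphi'$ satisfy $\lim_{\mathcal U}\langle\Lambda_n\varphi,\psi_n\rangle>0$. Let $u$ be the weak limit along $\mathcal U$ of
\[
\Lambda_n^*\psi_n=\avg_{b\in F_n}(\psi_n\zeta(b))\circ T_r(b)^{-1}.
\]
Then $\langle\varphi,u\rangle>0$. We reach a contradiction by showing that $u\in V$.

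Fix $g\in G$. Substituting $b=gd$ and using the F\o lner property, we see that $u\circ T_r(g)$ is the weak limit along $\mathcal U$ of
\begin{equation}\label{dual}
\avg_{d\in F_n}(\psi_n\zeta(gd))\circ T_r(d)^{-1}.
\end{equation}
For every $j<r$ we have
\begin{equation}\label{commute}
T_j(gd)\,T_r(d)^{-1}=T_j(d)\,T_r(d)^{-1}\,T_j(g).
\end{equation}
Indeed, if $j\geq0$, then $T_j(gd)=T_j(g)T_j(d)$, and $T_j(d)T_r(d)^{-1}$ involves only $\tau_{j+1},\dots,\tau_r$. If $j<0$, then $T_j(gd)=T_j(d)T_j(g)$, and $T_j(g)$ commutes with $T_r(d)$.

Give $Y':=\N\times G\times Y$ the mean $\nu'(F):=\lim_{\mathcal U}\avg_{d\in F_n}\nu_yF(n,d,y)$, and let the $\tau_j$ act on the last coordinate. For $j<r$ put
\[
f'_j(n,d,y):=f_j(y)\,f_j\big(T_j(d)T_r(d)^{-1}y\big),
\]
with the additional factor $\psi_n(T_r(d)^{-1}y)$ when $j=0$. By \eqref{dual} and \eqref{commute}, $\zeta(g)\cdot(u\circ T_r(g))$ is the projection of $\prod_{j<r}f'_j\circ T_j(g)$ from $L^2(\nu')$ to $L^2(\nu)$. The averages of the latter over $g$ converge by the induction hypothesis. Hence $u\in V$.
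\end{proof}

The second lemma is a form of the symmetry of Host's box measures \cite{Hostbox}.

\begin{lemma}\label{box}
Let $m$ be a two-sided invariant mean on $G$ and let $\omega$ be a mean on a set $Z$. Let $L$ be a left action and $R$ a right action of $G$ on $Z$, which commute and preserve $\omega$. For $f_0,\dots,f_3\in\ell^\infty(Z)$, put
\[
c(h,t):=\omega_z\,f_0(z)f_1(L_hz)f_2(R_tz)f_3(L_hR_tz).
\]
Then $m_hm_t\,c(h,t)=m_tm_h\,c(h,t)$.
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be the two iterated means on $G\times G$. We have $c(h,t)=\langle\gamma(h,t),f_3\rangle$, where
\[
\gamma(h,t):=\big(f_0\cdot(f_1\circ L_h)\cdot(f_2\circ R_t)\big)\circ(L_hR_t)^{-1}.
\]
We show that the weak means $u_M$ and $u_{M'}$ of $\gamma$ are equal.

Let $N\in\{M,M'\}$. By invariance of $N$ and the identity $R_{st}=R_tR_s$,
\begin{align*}
\langle\gamma(h,t),u_N\rangle&=N_{d,s}\langle\gamma(h,t),\gamma(hd,st)\rangle\\
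&=N_{d,s}\,\omega_z\ f_0(z)f_0(L_d^{-1}R_s^{-1}z)\cdot f_1(L_hz)f_1(L_hR_s^{-1}z)\\
&\hspace{6em}\cdot f_2(R_tz)f_2(R_tL_d^{-1}z).
\end{align*}
This is the inner product, in $L^2(N\otimes\omega)$, of a vector depending only on $h$ with a vector depending only on $t$. By \eqref{stable}, $\langle u_M,u_N\rangle=\langle u_{M'},u_N\rangle$. Thus $u_M-u_{M'}$ is orthogonal to both $u_M$ and $u_{M'}$, so it is zero.
\end{proof}

\section{A Fubini theorem for ergodic means}\label{secfubini}

In this section we prove Theorem \ref{fubini}. Fix a countable FC-group $G$ and an ergodic mean $m$ on it. By Lemma \ref{fc}, $m$ is two-sided invariant.

For finite $J\subseteq\N$, an \emph{iterated mean} on $G^J$ is obtained by applying $m$ to the coordinates one at a time, in some order. It is invariant under left and right translation of each coordinate. We allow $J=\varnothing$, in which case $G^J$ is a point.

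\begin{df}
Let $I\subseteq\N$ be finite. A \emph{word function} on $G^I$ is a finite linear combination of functions $x\mapsto\prod_Sf_S(x_S)$, where $S$ runs over the nonempty subsets of $I$ and $f_S\in\ell^\infty(G)$.
\end{df}

The word functions form an algebra, and a word function of some of the coordinates is also a word function of all of them.

\begin{lemma}\label{constants}
If one coordinate of a word function is given a fixed value, the result is a word function of the remaining coordinates.
\end{lemma}

\begin{proof}
It suffices to show that $f(x_{i_1}\cdots x_{i_p}\,c\,x_{i_{p+1}}\cdots x_{i_r})$ is a word function whenever $i_1<\dots<i_r$, $c\in G$ and $f\in\ell^\infty(G)$. If $p=0$, absorb $c$ into $f$. If $p>0$, the function equals the finite sum
\[
\sum_{s\in\Cl(c)}1_{\{g:\ gc=sg\}}(x_{i_p})\,f(x_{i_1}\cdots x_{i_{p-1}}\,s\,x_{i_p}\cdots x_{i_r}),
\]
and we conclude by induction on $p$.
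\end{proof}

When two variables are to be interchanged, there are three kinds of factors: those involving only the first, only the second, or both. We begin with the case where one kind is missing.

\subsection{The case of two factors}

\begin{lemma}\label{two}
Let $J\subseteq\N$ be finite, let $i\notin J$, and let $\nu$ be an iterated mean on $Y:=G^J$. Let $\xi(g,y)$ and $\eta(g,y)$ be word functions on $G^{\{i\}\cup J}$, where $g$ is the $i$th coordinate. Then
\[
m_tm_g\nu_y\ \xi(g,y)\eta(tg,y)=m_gm_t\nu_y\ \xi(g,y)\eta(tg,y).
\]
The same holds with $gt$ in place of $tg$.
\end{lemma}

\begin{proof}
Put $H:=L^2(\nu)\subseteq L^2(m\otimes\nu)$, and let $\bar\eta$ be the projection of $\eta$ onto $H$. Let $P$ be the projection of $L^2(m\otimes\nu)$ onto the vectors invariant under translations of $g$. By Lemma \ref{fc}, $P$ is the same for left and for right translations.

In both versions of the identity, the left side is $\langle\xi,P\eta\rangle$ by Fact \ref{met}, and the right side is $\langle\xi,\bar\eta\rangle$ by invariance of $m_t$. As $H$ consists of invariant vectors, it suffices to prove that $P\eta\in H$. By linearity we may assume that
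\[
\eta(g,y)=f(g)\,\theta_g(y),
\]
where $|f|\leq1$ and $\theta_g(y)$ is a product of factors $f_S(x_S)$ with $S\cap J\neq\varnothing$.

We first bring $\theta_g$ into the form of Lemma \ref{walsh}. Relabel the coordinates so that, in increasing order, they read
\[
y_{-l},\dots,y_{-1},\ g,\ y_1,\dots,y_r.
\]
Let $\tau_1(g)$ send $y_1$ to $gy_1$, and let $\tau_{-1}(g)$ send $y_{-1}$ to $y_{-1}g^{-1}$. For $j\geq2$, put
\begin{align*}
\tau_j(g)&:\ (y_{j-1},y_j)\mapsto(y_{j-1}g^{-1},\,gy_j),\\
\tau_{-j}(g)&:\ (y_{-j},y_{-j+1})\mapsto(y_{-j}g^{-1},\,gy_{-j+1}).
\end{align*}
In each case the other coordinates are fixed. These are $\nu$-preserving left actions. They commute, since each side of each coordinate is used by at most one of them.

For $j>0$, the map $T_j(g)$ sends $y_j$ to $gy_j$ and sends $y_p$ to $gy_pg^{-1}$ for $0<p<j$. For $j<0$, it sends $y_j$ to $y_jg$ and sends $y_p$ to $g^{-1}y_pg$ for $j<p<0$. So its effect on any increasing product of $y$'s that contains $y_j$ is to insert $g$ in its proper place. Assign each factor of $\theta_g$ that involves $g$ to some $y_j$ that it also involves, and collect the other factors in $f_0$. This gives
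\[
\theta_g=\prod_{j=-l}^rf_j\circ T_j(g)\qquad\text{with }f_j\in\ell^\infty(Y).
\]

The function $\theta_g\otimes\theta_g$ has the same form for the diagonal actions on $Y\times Y$, and the Hilbert tensor product $H\otimes H$ embeds isometrically in $L^2(\nu\otimes\nu)$. Fix a left F\o lner sequence $(F_n)$. By Lemma \ref{fc}, $(F_ng_n)$ is two-sided for every choice of $(g_n)$. Lemma \ref{walsh} therefore gives $C\in H\otimes H$ such that
\[
\delta_n:=\sup_{g\in G}\Big\|\avg_{t\in F_n}\theta_{tg}\otimes\theta_{tg}-C\Big\|\longrightarrow0.
\]

Put $\eta_n(g,y):=\avg_{t\in F_n}\eta(tg,y)$. Then $\eta_n\to P\eta$ by Fact \ref{met}. Given $\epsilon>0$, choose bounded functions $v_1,\dots,v_q$, orthonormal in $H$, whose span $E$ is such that $C$ lies within $\epsilon$ of $E\otimes E$. For every $g$ and every unit vector $v\in H$ orthogonal to $E$, the Cauchy--Schwarz inequality gives
\[
\langle\eta_n(g,\cdot),v\rangle^2\leq\avg_{t\in F_n}\langle\theta_{tg},v\rangle^2\leq\langle C,v\otimes v\rangle+\delta_n\leq\epsilon+\delta_n.
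\]
Thus $\eta_n(g,\cdot)$ lies within $\sqrt{\epsilon+\delta_n}$ of its projection to $E$, which is
\[
\sum_{p=1}^q\Big(\avg_{t\in F_n}\varphi_p(tg)\Big)v_p,\qquad\text{where }\varphi_p(g):=\langle\eta(g,\cdot),v_p\rangle.
\]
Each $\varphi_p$ is a bounded function on $G$. Since $m$ is ergodic, Facts \ref{ergodic} and \ref{met} show that this sum converges in $L^2(m\otimes\nu)$ to $\sum_pm(\varphi_p)v_p\in H$. Hence $P\eta$ lies within $\sqrt\epsilon$ of $H$. As $\epsilon$ was arbitrary, $P\eta\in H$.
\end{proof}

\subsection{The general case}

We reduce the general interchange to a statement about a function of three variables. The six orders of these variables form a hexagon, and Lemmas \ref{box} and \ref{two} supply five of its edges.

\begin{proof}[Proof of Theorem \ref{fubini}]
It suffices to show that two consecutive means may be interchanged. Fix the values of the variables whose means stand to the left of these two. By Lemma \ref{constants}, what we must prove is the following. Let $i<i'$ lie outside a finite set $J$, let $\nu$ be an iterated mean on $Y:=G^J$, and let $F(h,g,y)$ be a word function on $G^{\{i,i'\}\cup J}$, with $h$ in position $i$ and $g$ in position $i'$. Then
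\begin{equation}\label{swap}
m_hm_g\nu_y\,F=m_gm_h\nu_y\,F.
\end{equation}

For $S\subseteq J$, factor $y_S=y_S^-\,y_S^0\,y_S^+$ according to whether the indices lie below $i$, between $i$ and $i'$, or above $i'$. Empty products equal $e$. By linearity we may assume that
\[
F(h,g,y)=U(h,y)\,V(e,g,y)\,W(h,g,y),
\]
where $U$ collects the factors not involving $g$, and
\[
V(a,b,y)=\prod_{S\subseteq J}v_S(y_S^-\,a\,y_S^0\,b\,y_S^+),\qquad
W(a,b,y)=\prod_{S\subseteq J}w_S(y_S^-\,a\,y_S^0\,b\,y_S^+)
\]
for some $v_S,w_S\in\ell^\infty(G)$.

For $c\in G$, let $c\cdot y$ be obtained from $y$ by replacing $y_j$ with $cy_jc^{-1}$ for all $j\in J$ with $i<j<i'$. This action preserves $\nu$, and
\begin{equation}\label{slide}
V(ac,b,y)=V(a,cb,c\cdot y),\qquad W(ac,b,y)=W(a,cb,c\cdot y).
\end{equation}

Put $\xi(h,g,y):=V(e,g,y)W(h,g,y)$. Let $\mathcal H$ be the Hilbert space obtained from the bounded maps $G\to L^2(\nu)$ and the form $m_h\langle\Phi(h),\Psi(h)\rangle$. We define two vectors of $\mathcal H$.
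\begin{itemize}
\item $D$ sends $h$ to the weak mean in $L^2(\nu)$ of $g\mapsto\xi(h,g,\cdot)$.
\item $D'$ is the weak mean in $\mathcal H$ of $g\mapsto\xi(\cdot,g,\cdot)$.
\end{itemize}
The two sides of \eqref{swap} are $\langle U,D\rangle$ and $\langle U,D'\rangle$, so it suffices to prove that $D=D'$. Set
\begin{equation}\label{first}
Q(h,g,t):=\nu_y\ \xi(h,g,y)\,\xi(h,gt,y).
\end{equation}
Abbreviate $m_hm_gm_tQ$ to $[hgt]$, and likewise for the other five orders. Expand the inner products of $D$ and $D'$, calling the second copy of the variable $g$ by the name $g'$. Its mean may be placed to the right of $m_g$, so we may substitute $g'=gt$. This gives
\begin{equation}\label{three}
\langle D,D\rangle=[hgt],\qquad\langle D',D\rangle=[ght],\qquad\langle D',D'\rangle=[gth].
\end{equation}
We show that all six orders give the same value.

First apply Lemma \ref{two} to \eqref{first}, in two ways. We may fix $h$, using Lemma \ref{constants}. We may also count $h$ among the parameters, with iterated mean $m_h\nu_y$. We obtain
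\[
[hgt]=[htg]\qquad\text{and}\qquad[gth]=[tgh].
\]

Next replace $y$ by $g\cdot y$ in \eqref{first}. By \eqref{slide},
\[
Q(h,g,t)=\nu_y\ \alpha(g,t,y)\,\beta(hg,t,y),
\]
where
\[
\alpha(a,t,y):=V(a,e,y)V(a,t,y),\qquad\beta(a,t,y):=W(a,e,y)W(a,t,y).
\]
These are word functions, with $a$ in position $i$ and $t$ in position $i'$. Apply Lemma \ref{two} again, either fixing $t$ or counting it among the parameters. We obtain
\[
[thg]=[tgh]\qquad\text{and}\qquad[hgt]=[ght].
\]

Finally, give $G\times Y$ the mean $\omega:=m\otimes\nu$. The actions
\[
L_h(g,y):=(hg,h\cdot y),\qquad R_t(g,y):=(gt,y)
\]
commute and preserve $\omega$. Put $v(g,y):=V(e,g,y)$ and $w(g,y):=W(e,g,y)$. By \eqref{slide},
\[
m_g\,Q(h,g,t)=\omega_z\ v(z)\,w(L_hz)\,v(R_tz)\,w(L_hR_tz).
\]
So Lemma \ref{box} gives $[htg]=[thg]$.

Altogether,
\[
[ght]=[hgt]=[htg]=[thg]=[tgh]=[gth].
\]
By \eqref{three}, $\|D-D'\|^2=0$, as required.
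\end{proof}

\section{The finite index case}\label{secfinite}

We now prove the implication (1)$\Rightarrow$(2) of Theorem \ref{main}, in the following form.

\begin{thm}\label{finite}
Let $G$ be a countably infinite amenable group in which $\FC(G)$ has finite index. If $\BD(A)>0$ and $k\in\N$, then there are infinite $B_1,\dots,B_k\subseteq G$ with $e\in B_i$ for $i<k$ and $B_1\cdots B_k\subseteq A$.
\end{thm}

\subsection{The case of an FC-group}

In this subsection $G$ is a countably infinite FC-group and $m$ is an ergodic mean on it. Call $U\subseteq G^k$ a \emph{word set} if $1_U$ is a word function. By Theorem \ref{fubini}, all iterated means give a word set $U$ the same measure, which we denote by $M(U)$.

\begin{lemma}\label{greedy}
If $U\subseteq G^k$ is a word set with $M(U)>0$, then there are infinite $B_1,\dots,B_k\subseteq G$ with $B_1\times\dots\times B_k\subseteq U$.
\end{lemma}

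\begin{proof}
For $i\leq k$ and $b\in G$, let $U^{i,b}$ be the set of $x\in U$ that remain in $U$ when $x_i$ is replaced by $b$. By Lemma \ref{constants}, this is a word set. We claim that for each $i$ there are infinitely many $b$ with $M(U^{i,b})>0$.

Let $\nu$ be an iterated mean on the coordinates other than the $i$th. Let $\xi(b)\in L^2(\nu)$ be the indicator function of the section of $U$ at $x_i=b$. By Theorem \ref{fubini}, we may compute $M$ with the mean of $x_i$ leftmost. Then \eqref{stable} gives
\[
m_b\,M(U^{i,b})=m_bm_{x_i}\langle\xi(b),\xi(x_i)\rangle=\|\bar\xi\|^2\geq\langle\bar\xi,1\rangle^2=M(U)^2>0.
\]
Since $G$ is infinite, $m$ vanishes on finite sets, and the claim follows.

Let $i_1,i_2,\dots$ run cyclically through $1,\dots,k$, and put $U_0:=U$. Using the claim, recursively choose distinct elements $b_n\in G$ such that
\[
U_n:=U_{n-1}^{\,i_n,b_n}\subseteq U_{n-1}
\]
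satisfies $M(U_n)>0$. Put $B_i:=\{b_n:\ i_n=i\}$.

A point of $B_1\times\dots\times B_k$ has coordinates $b_{n_1},\dots,b_{n_k}$ in some order, where $n_1>\dots>n_k$. Start with any point of the nonempty set $U_{n_1}$. Replacing its coordinate $i_{n_1}$ by $b_{n_1}$ gives a point of $U_{n_1-1}\subseteq U_{n_2}$. Replacing next the coordinate $i_{n_2}$ by $b_{n_2}$ gives a point of $U_{n_2-1}$, and so on. After $k$ steps we arrive at the given point, which therefore lies in $U$.
\end{proof}

\begin{lemma}\label{cube}
If $m(A)>0$ and $k\in\N$, then there are infinite $B_1,\dots,B_k\subseteq G$ with $e\in B_i$ for $i<k$ and $B_1\cdots B_k\subseteq A$.
\end{lemma}

\begin{proof}
For $X\subseteq G$, consider the word set
\[
U_k(X):=\{x\in G^k:\ x_S\in X\text{ for all }S\subseteq\{1,\dots,k\}\text{ with }k\in S\}.
\]
We show by induction on $k$ that $M(U_k(X))\geq m(X)^{2^{k-1}}$ for all $X$. This is clear for $k=1$. For $k\geq2$, the section of $U_k(X)$ at $x_1=h$ is $U_{k-1}(X\cap h^{-1}X)$. By Facts \ref{ergodic} and \ref{met}, $m_h\,m(X\cap h^{-1}X)=m(X)^2$. So the induction hypothesis and Jensen's inequality give
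\[
M(U_k(X))\geq m_h\big(m(X\cap h^{-1}X)^{2^{k-2}}\big)\geq m(X)^{2^{k-1}}.
\]
Now apply Lemma \ref{greedy} to $U_k(A)$, and adjoin $e$ to each of $B_1,\dots,B_{k-1}$.
\end{proof}

\subsection{The case of a finite extension}

\begin{proof}[Proof of Theorem \ref{finite}]
The group $H:=\FC(G)$ is a countably infinite FC-group. Take a left invariant mean $\mu$ on $G$ with $\mu(A)>0$, and a coset $Ht$ with $\mu(A\cap Ht)>0$. Then $X\mapsto\mu(Xt)/\mu(Ht)$ is a left invariant mean on $H$ that gives $A':=At^{-1}\cap H$ positive measure. By Fact \ref{ergodic}, some ergodic mean on $H$ does the same. Apply Lemma \ref{cube} to $A'$, and replace $B_k$ by $B_kt$.
\end{proof}

\section{The infinite index case}\label{secinfinite}

The following result gives the implication (3)$\Rightarrow$(1), and so completes the proof of Theorem \ref{main}. The idea of using sparse right translates of F\o lner sets to build a set that is large on only one side is well known; see \cite{BHM}, and see \cite{CM} for related counterexamples on product sets.

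\begin{thm}\label{infinite}
Let $G$ be a countable amenable group in which $\FC(G)$ has infinite index. Then there is $A\subseteq G$ with $\BD(A)=1$ that contains no product of two infinite sets.
\end{thm}

\begin{proof}
Put $H:=\FC(G)$, enumerate $G\setminus H$ as $t_1,t_2,\dots$, and fix a left F\o lner sequence $(F_n)$. Recursively choose $g_n\in G$ such that:
\begin{enumerate}
\item[(a)] $g_nt_jg_n^{-1}\notin F_n^{-1}F_n$ for all $j\leq n$;
\item[(b)] $F_ng_n$ is disjoint from $F_lg_lsH$ for all $l<n$ and all $s\in\{e,t_1^{\pm1},\dots,t_n^{\pm1}\}$.
\end{enumerate}
Condition (a) excludes finitely many left cosets of the centralizers of $t_1,\dots,t_n$, and (b) excludes finitely many cosets of $H$. All of these subgroups have infinite index, so their left cosets are null for any left invariant mean. Hence a suitable $g_n$ exists.

Let $A:=\bigcup_nF_ng_n$. Then $\BD(A)=1$. By (b), $A$ meets each coset of $H$ in a finite set.

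For each $j$, only finitely many $a\in A$ satisfy $at_j\in A$. To see this, suppose that $a\in F_ng_n$ and $at_j\in F_lg_l$ with $n\geq j$. Then (b) forces $l=n$. Hence $g_nt_jg_n^{-1}\in F_n^{-1}F_n$, contrary to (a).

Now suppose that $BC\subseteq A$, with $B$ nonempty and $C$ infinite. For $b\in B$, the infinite set $bC\subseteq A$ does not lie in one coset of $H$. So there are $c,c'\in C$ and $j$ with $c^{-1}c'=t_j$. Every $a\in Bc$ satisfies $a\in A$ and $at_j\in A$. Therefore $B$ is finite.
\end{proof}

By (a), the F\o lner sequence $(F_ng_n)$ is far from two-sided. So Theorem \ref{infinite} has no bearing on the following extension of \cite[Question 5.19]{Problems}, which we have not been able to answer.

\begin{question}
Let $G$ be a countably infinite amenable group, and let $A\subseteq G$ have positive upper density along a two-sided F\o lner sequence. Does $A$ contain a product of $k$ infinite sets for every $k$?
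\end{question}

Theorem \ref{finite} gives a positive answer when $\FC(G)$ has finite index. Our proof uses the finiteness of conjugacy classes only through Lemmas \ref{fc} and \ref{constants}.

\begin{thebibliography}{99}

\bibitem{AJS} E. Ackelsberg, A. Jamneshan and O. Shalom, \emph{Unique ergodicity of systems of finite order and the density finite sums theorem in arbitrary abelian groups}, arXiv:2611.09333.

\bibitem{Austin} T. Austin, \emph{A proof of Walsh's convergence theorem using couplings}, arXiv:1310.3219.

\bibitem{BHM} V. Bergelson, N. Hindman and R. McCutcheon, \emph{Notions of size and combinatorial properties of quotient sets in semigroups}, Topology Proc. \textbf{23} (1998), 23--60.

\bibitem{CM} D. Charamaras and A. Mountakis, \emph{Finding product sets in some classes of amenable groups}, Forum Math. Sigma \textbf{13} (2025).

\bibitem{DGJLLM} M. Di Nasso, I. Goldbring, R. Jin, S. Leth, M. Lupini and K. Mahlburg, \emph{On a sumset conjecture of Erd\H{o}s}, Canad. J. Math. \textbf{67} (2015), 795--809.

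\bibitem{Hostbox} B. Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. \textbf{195} (2009), 31--49.

\bibitem{Host} B. Host, \emph{A short proof of a conjecture of Erd\H{o}s proved by Moreira, Richter and Robertson}, Discrete Anal. (2019), Paper No. 19.

\bibitem{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. \textbf{161} (2005), 397--488.

\bibitem{KMRR} B. Kra, J. Moreira, F. K. Richter and D. Robertson, \emph{Infinite sumsets in sets with positive density}, J. Amer. Math. Soc. \textbf{37} (2024), 637--682.

\bibitem{Problems} B. Kra, J. Moreira, F. K. Richter and D. Robertson, \emph{Problems on infinite sumset configurations in the integers and beyond}, arXiv:2311.06197.

\bibitem{KMRRfs} B. Kra, J. Moreira, F. K. Richter and D. Robertson, \emph{The density finite sums theorem}, Invent. Math. \textbf{243} (2026), 1--31.

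\bibitem{KMRRshort} B. Kra, J. Moreira, F. K. Richter and D. Robertson, \emph{A short proof of Erd\H{o}s's $B+C$ conjecture}, arXiv:2603.27258.

\bibitem{LS} S. Li and Y. Su, \emph{Solutions to several problems on infinite sumset configurations}, arXiv:2610.39637.

\bibitem{MP} A. Martin-Pizarro and D. Palac\'in, \emph{Infinite sumsets via model theory}, arXiv:2611.11543.

\bibitem{MRR} J. Moreira, F. K. Richter and D. Robertson, \emph{A proof of a sumset conjecture of Erd\H{o}s}, Ann. of Math. \textbf{189} (2019), 605--652.

\bibitem{Paterson} A. L. T. Paterson, \emph{Amenable groups for which every topological left invariant mean is invariant}, Pacific J. Math. \textbf{84} (1979), 391--397.

\bibitem{Walsh} M. N. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. \textbf{175} (2012), 1667--1688.

\bibitem{ZK} P. Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, J. Anal. Math. \textbf{130} (2016), 219--241.

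\end{thebibliography}

\end{document}
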